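\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{Volume preserving Runge tubes and Wiegerinck's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wiegerinck's conjecture predicts that the Bergman space of a pseudoconvex domain in $\C^n$ is either zero or infinite dimensional. We disprove it in every dimension $n\geq 2$, by constructing a pseudoconvex Runge domain of finite volume on which every square integrable holomorphic function is constant. For $n\geq 3$ we obtain every positive dimension within the same class of domains, and for large $n$ the Bergman space of a pseudoconvex domain can be the space of canonical forms of any given projective manifold. We also give a counterexample in $\C^2$ with real analytic boundary. The proofs combine Levi-flat hypersurfaces in algebraic surfaces with a volume preserving version of the Runge tube theorem of Forstneri\v c and Wold.
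\end{abstract}

\maketitle

\section{Introduction}

A basic question in $L^2$ theory is how many square integrable holomorphic functions a domain $\Omega\subset\C^n$ carries. Denote their space, the \emph{Bergman space}, by $A^2(\Omega)$. The model case is the toric one. If
$$
\Omega=\{z\in(\C^*)^n:(\log|z_1|,\dots,\log|z_n|)\in Q\}
$$
for a convex domain $Q\subset\mathbb R^n$, then $A^2(\Omega)$ is spanned by the monomials $z^{\alpha-(1,\dots,1)}$, $\alpha\in\Z^n$, with
\begin{equation}\label{eq:toric}
\int_Q e^{2\alpha\cdot x}\,dx<\infty .
\end{equation}
The real solutions $\alpha$ of \eqref{eq:toric} form an open cone, which contains either no lattice point or infinitely many. Wiegerinck \cite{Wie84} proved the same dichotomy for all domains in $\C$. He also found toric domains in $\C^2$ whose Bergman space has any prescribed finite dimension. They are not pseudoconvex, and his work led to the following problem.

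\begin{conjecture}[Wiegerinck's conjecture]\label{conj}
If $\Omega\subset\C^n$ is a pseudoconvex domain, then $\dim A^2(\Omega)$ is $0$ or $\infty$.
\end{conjecture}

The conjecture has been proved for several classes of Hartogs domains \cite{Juc12, Bou21}, for balanced domains in $\C^2$ \cite{PZ17}, and for domains which have a smooth psh function that is bounded above and somewhere strictly psh \cite{GHH17}.

The sharp Ohsawa--Takegoshi theory suggests a general strategy: deform $\Omega$ to a more symmetric domain and extend $L^2$ functions back from there. B\l ocki and Zwonek \cite{BZ20} attacked the conjecture in this way, using the Azukawa indicatrix. He, Testorf and Wang \cite{HTW} continued the deformation all the way to a toric model. For projective manifolds they bounded the number of $L^2$ sections from below by a number of lattice points \cite[Corollary B']{HTW}. We show that the toric dichotomy is nevertheless not universal: Conjecture \ref{conj} is false for every $n\geq2$.

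\subsection{Domains of finite volume}

A domain $\Omega\subset\C^n$ is \emph{Runge} if the polynomials are dense in $\OO(\Omega)$. If $\Omega$ has finite volume $|\Omega|$, then $1\in A^2(\Omega)$, so the conjecture predicts that $A^2(\Omega)$ is infinite dimensional.

\medskip

\noindent
\textbf{Theorem A.} \emph{For every $n\geq2$ there is a pseudoconvex Runge domain $\Omega\subset\C^n$ of finite volume such that $A^2(\Omega)$ consists of the constant functions.}

\medskip

\noindent
\textbf{Remark.} \emph{The Bergman kernel of $\Omega$ is the constant $1/|\Omega|$. This has a consequence for bounded domains. After an affine change, $\Omega$ contains the closed unit ball. Exhaust it by smoothly bounded strictly pseudoconvex domains $D_j$. Their kernels converge locally uniformly to that of $\Omega$. Thus, for large $j$, the $D_j$ contain the unit ball and have uniformly bounded volume, while their Bergman metrics tend to zero on the ball.}

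\subsection{Prescribing the Bergman space}

From dimension three on, pseudoconvexity puts no restriction on the size of the Bergman space.

\medskip

\noindent
\textbf{Theorem B.} \emph{For every $n\geq3$ and $k\geq1$ there is a pseudoconvex Runge domain $\Omega\subset\C^n$ of finite volume with $\dim A^2(\Omega)=k$.}

\medskip

\noindent
\textbf{Remark.} \emph{Since $A^2(\C^n)=0$ and the ball has an infinite dimensional Bergman space, this determines the possible values of $\dim A^2$ for pseudoconvex domains in $\C^n$, $n\geq 3$. For $n=2$ the values $0,1,\infty$ occur. We do not know whether there are others.}

\medskip

Identify $f\in A^2(\Omega)$ with the $n$-form $f\,dz$. Our construction for Theorem B identifies $A^2(\Omega)$ with the space of holomorphic one-forms on a curve of genus $k$. If we drop the volume condition, the curve may be replaced by any projective manifold.

\medskip

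\noindent
\textbf{Theorem B'.} \emph{Let $X$ be a projective manifold of dimension $d\geq1$ and let $n\geq 2d+1$. There exist a pseudoconvex domain $\Omega\subset\C^n$, a holomorphic submersion $\pi$ of $\Omega$ onto a Zariski open subset of $X$, and a holomorphic $(n-d)$-form $\sigma$ on $\Omega$, such that $u\mapsto\pi^*u\wedge\sigma$ is an isometry from $H^0(X,K_X)$ onto $A^2(\Omega)$.}

\subsection{Domains with smooth boundary}

The domains above come from a limit process, and we have no control of their boundary. Regularity of the boundary does not save the conjecture either.

\medskip

\noindent
\textbf{Theorem C.} \emph{There exist a cubic polynomial $P$ on $\C^2$ and a pseudoconvex domain $\Omega\subset\C^2$ with smooth real analytic boundary such that $A^2(\Omega)$ is spanned by $1/P$.}

\medskip

The finite dimensionality in all our examples has a classical source. Grauert \cite{Gra63} found pseudoconvex manifolds with Levi-flat boundary on which every holomorphic function is constant. By theorems of Arnol'd \cite{Arn76}, Ueda \cite{Ued83} and Koike \cite{Koi17}, such manifolds also occur in rational surfaces; see Brunella \cite{Bru10} and Koike--Uehara \cite{KU19}. They are not Stein. We make them Stein by deleting hypersurfaces, which creates many holomorphic functions but no new $L^2$ form of top degree.

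The main task is then to place the resulting manifold in $\C^n$ so that its $L^2$ form becomes $dz$. This is done in section 2, which builds on the Runge tubes of Forstneri\v c and Wold \cite{FW20}. Section 3 constructs the Levi-flat models, and section 4 proves the theorems.

\bigskip

\noindent
\textbf{List of notations.}

\begin{itemize}
\item[(1)] psh: plurisubharmonic; domains and manifolds are connected;
\item[(2)] $dz:=dz_1\wedge\dots\wedge dz_n$; $\iota_V$: contraction with the vector field $V$;
\item[(3)] $\HH(M)$: space of $L^2$ holomorphic forms of top degree on $M$ --- \eqref{eq:H};
\item[(4)] $Y_k$, $\eta$: an affine curve of genus $k$ and a one-form on it --- \eqref{eq:Y};
\item[(5)] $T:=(\C^*)^2$ and $\omega_T:=dw_1\wedge dw_2/(w_1w_2)$.
\end{itemize}

\section{Volume preserving Runge tubes}

\subsection{Square integrable forms}

For a complex manifold $M$ of dimension $n$, put
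\begin{equation}\label{eq:H}
\HH(M):=\Big\{u\in H^0(M,K_M):\int_M i^{n^2}u\wedge\bar u<\infty\Big\}.
\end{equation}
No metric is involved, so $\HH(M)$ is a biholomorphic invariant. For $\Omega\subset\C^n$ we have $\HH(\Omega)=A^2(\Omega)\,dz$. We need two standard facts.

\begin{lemma}\label{le:L2}
{\rm (1)} If $Z$ is a proper closed analytic subset of $M$, then $\HH(M\setminus Z)=\HH(M)$.

{\rm (2)} If $\HH(M')=\C\,\omega'$, where $\omega'$ has no zeros, then $\HH(M\times M')=\HH(M)\wedge\omega'$.
\end{lemma}

\begin{proof}
(1) is the $L^2$ Riemann extension theorem. For (2), let $u\in\HH(M\times M')$. Write $u=f\,dz\wedge\omega'$, where $z$ is a local coordinate on $M$. By Fubini's theorem, $f(z,\cdot)\,\omega'\in\HH(M')$ for almost every $z$. Hence $f$ depends only on $z$, and $u=v\wedge\omega'$ with $v\in H^0(M,K_M)$. By Fubini's theorem again, $v\wedge\omega'$ is square integrable if and only if $v$ is.
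\end{proof}

\subsection{Main Theorem}

Our starting point is the following result, which we state for the target $\C^n$.

\begin{theorem}[Forstneri\v c--Wold \cite{FW20}]\label{th:FW}
Let $Y$ be a closed complex submanifold of $\C^n$ with $0<\dim Y<n$. Then the total space of the normal bundle of $Y$ is biholomorphic to a Runge domain in $\C^n$.
\end{theorem}

Its proof expands a thin tube around $Y$ by automorphisms of $\C^n$, and it gives no information on the Jacobian. We prove a version with prescribed Jacobian for the curves
\begin{equation}\label{eq:Y}
Y_k:=\{(x,y)\in\C^2:y^2=1-x^{2k+1}\},\qquad \eta:=\frac{dx}{y},\qquad k\geq1 .
\end{equation}
The curve $Y_k$ is a compact Riemann surface of genus $k$ with one point removed. The form $\eta$ is holomorphic and has no zeros on $Y_k$. By Lemma \ref{le:L2} (1),
\begin{equation}\label{eq:HY}
\HH(Y_k)={\rm span}\,\{\eta,x\eta,\dots,x^{k-1}\eta\}.
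\end{equation}

\medskip

\noindent
\textbf{Main Theorem.} \emph{For every $k\geq1$ there is a biholomorphic map $F$ from $Y_k\times\C$ onto a Runge domain in $\C^2$ such that
$$
F^*(dz_1\wedge dz_2)=\eta\wedge dt,
$$
where $t$ is the coordinate on the second factor.}

\medskip

We follow the expansion scheme of \cite{FW20}, but with automorphisms of constant Jacobian. This meets an obstruction, namely the periods of $z_2\,dz_1$ on the curve. So we first change the embedding of $Y_k$.

\subsection{An exact embedding of the curve}

\begin{lemma}\label{le:exact}
There is a proper holomorphic embedding of $Y_k$ in $\C^2$ under which $z_2\,dz_1$ pulls back to an exact form.
\end{lemma}

\begin{proof}
Put $m:=2k+1$ and consider the entire function
$$
I(\lambda):=\int_0^1e^{\lambda s^m}\sqrt{1-s^m}\,ds .
$$
We have $|I(\lambda)|\leq e^{|\lambda|}$. If $I$ had no zero, Hadamard's theorem would give $I(\lambda)=e^{a\lambda+b}$, and so $I(0)I''(0)=I'(0)^2$. But the Cauchy--Schwarz inequality gives $I(0)I''(0)>I'(0)^2$. Thus we can fix $\lambda\in\C$ with $I(\lambda)=0$.

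The map $(x,y)\mapsto(x,ye^{\lambda x^m})$ is an automorphism of $\C^2$, so it embeds $Y_k$ properly. It pulls $z_2\,dz_1$ back to $\beta:=ye^{\lambda x^m}dx$.

Let $S\subset\C$ be the union of the segments $[0,\zeta]$ with $\zeta^m=1$. It contains all branch values of the double cover $x:Y_k\to\C$. Since $m$ is odd, the complement of $x^{-1}(S)$ in the compactified curve is an open disc containing the point at infinity. Hence $Y_k$ deformation retracts onto the graph $x^{-1}(S)$. This graph has the two vertices $(0,\pm1)$ and $m$ edges, each running from $(0,1)$ through a point $(\zeta,0)$ to $(0,-1)$. The integral of $\beta$ along such an edge is $2\zeta I(\lambda)=0$. So all periods of $\beta$ vanish.
\end{proof}

For the next two subsections we write $Y$ for $Y_k$ and identify it with its image under this embedding.

\subsection{Expanding a thin tube}

The normal bundle of $Y$ is trivial, since $Y$ is an open Riemann surface. By the Docquier--Grauert theorem (see \cite[section 3.3]{For17}), the inclusion of $Y$ extends to an injective holomorphic map $G_0$ from a neighbourhood of $Y\times\{0\}$ in $Y\times\C$ into $\C^2$. Write $G_0^*dz=g\,\eta\wedge dt$, where $g$ has no zeros. Near $Y\times\{0\}$ we may take
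$$
\tau(p,t):=\int_0^tg(p,s)\,ds
$$
as a new fibre coordinate, and then $\eta\wedge d\tau=g\,\eta\wedge dt$. Renaming $\tau$ as $t$, we obtain a positive continuous function $\rho$ on $Y$ and an injective holomorphic map
\begin{equation}\label{eq:G}
G:U:=\{(p,t):|t|<\rho(p)\}\to\C^2,\qquad G(p,0)=p,\qquad G^*dz=\eta\wedge dt .
\end{equation}

For a holomorphic function $H$, define the vector field $X_H$ by $\iota_{X_H}dz=dH$.

\begin{lemma}\label{le:Ham}
The vector field $V:=G_*(t\,\partial/\partial t)$ can be written as $V=z_2\,\partial/\partial z_2+X_H$ with $H\in\OO(G(U))$.
\end{lemma}

\begin{proof}
Put $\gamma:=\iota_{V-z_2\partial/\partial z_2}\,dz=\iota_Vdz+z_2\,dz_1$. By \eqref{eq:G}, $G^*(\iota_Vdz)=-t\eta$. Hence $d(\iota_Vdz)=dz$, and $\gamma$ is closed. The restriction of $\gamma$ to $Y$ is $z_2\,dz_1$, which is exact by Lemma \ref{le:exact}. Since $G(U)$ deformation retracts onto $Y$, we get $\gamma=dH$.
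\end{proof}

Put
$$
K_j:=Y\cap\{|z|\leq j\},\qquad L_j:=K_j\times\{|t|\leq j\}.
$$
As $Y$ is closed in $\C^2$, each $K_j$ is compact and polynomially convex. So it has a compact polynomially convex neighbourhood $N_j\subset G(U)$. Choose $\varepsilon_1>\varepsilon_2>\dots>0$ so small that
$$
G_j(p,t):=G(p,\varepsilon_jt)
$$
is defined near $L_j$ and maps $L_j$ into the interior of $N_j$.

The next lemma is an instance of the Anders\'en--Lempert method \cite{And90, AL92, FR93}.

\begin{lemma}\label{le:AL}
For every $j$ and $\delta>0$ there is an automorphism $B$ of $\C^2$ with constant Jacobian $\varepsilon_j/\varepsilon_{j+1}$ such that $|B\circ G_{j+1}-G_j|<\delta$ on $L_j$.
\end{lemma}

\begin{proof}
Put $s_0:=\log(\varepsilon_j/\varepsilon_{j+1})$. For $(p,t)\in L_j$, the path
$$
s\mapsto G(p,e^s\varepsilon_{j+1}t),\qquad 0\leq s\leq s_0,
$$
is an integral curve of $V$ from $G_{j+1}(p,t)$ to $G_j(p,t)$. It stays in $G_j(L_j)$, a compact subset of the interior of $N_j$.

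By the Oka--Weil theorem, the function $H$ of Lemma \ref{le:Ham} is a uniform limit of polynomials on $N_j$. By the Cauchy estimates and Gr\"onwall's inequality, we can therefore choose a polynomial $R$ with the following property. The flow $\varphi_s$ of $V':=z_2\,\partial/\partial z_2+X_R$ exists on $G_{j+1}(L_j)$ for $0\leq s\leq s_0$, and $|\varphi_{s_0}\circ G_{j+1}-G_j|<\delta/2$ on $L_j$.

Up to a constant, $R$ is a finite sum of powers $\ell^d$ of linear forms. We have $X_{\ell^d}=\ell^{d-1}v$ for a constant vector $v$ with $\ell(v)=0$. Its flow $z\mapsto z+s\,\ell(z)^{d-1}v$ consists of automorphisms of Jacobian $1$. The flow of $z_2\,\partial/\partial z_2$ consists of automorphisms of Jacobian $e^s$.

Let $\Theta_s$ be the composition of all these flows at time $s$. Then $\Theta_s$ is an automorphism of Jacobian $e^s$, and $\Theta_s(z)=z+sV'(z)+O(s^2)$ locally uniformly. By the convergence of Euler's method (see \cite[section 4.8]{For17}), the $r$-th iterate of $\Theta_{s_0/r}$ tends to $\varphi_{s_0}$ uniformly on $G_{j+1}(L_j)$ as $r\to\infty$. Its Jacobian is exactly $e^{s_0}$, so for large $r$ it can be taken as $B$.
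\end{proof}

\subsection{Proof of the Main Theorem}

Fix a dense sequence $f_1,f_2,\dots$ in $\OO(Y\times\C)$. We construct automorphisms $A_j$ of $\C^2$ with constant Jacobian $1/\varepsilon_j$, and polynomials $P_{ij}$ for $i\leq j$, such that the maps $F_j:=A_j\circ G_j$ satisfy
\begin{align}
\sup_{L_j}|F_{j+1}-F_j|&<2^{-j},\label{eq:conv}\\
\sup_{L_l}|P_{il}\circ F_j-f_i|&<1/l\qquad\text{for } i\leq l\leq j.\label{eq:Runge}
\end{align}

Start with $A_1(z):=(z_1,z_2/\varepsilon_1)$. Suppose that $A_j$ has been chosen and that \eqref{eq:Runge} holds for $l<j$. The map $F_j^{-1}$ is holomorphic on $A_j(G(U))$. This is a neighbourhood of the polynomially convex set $A_j(N_j)$, which contains $F_j(L_j)$. The Oka--Weil theorem applied to $f_i\circ F_j^{-1}$ gives polynomials $P_{ij}$ satisfying \eqref{eq:Runge} for $l=j$. Now put $A_{j+1}:=A_j\circ B$, with $B$ as in Lemma \ref{le:AL}. If $\delta$ is small, then \eqref{eq:conv} holds, and the finitely many strict inequalities \eqref{eq:Runge} remain true with $F_{j+1}$ in place of $F_j$. This completes the induction.

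Each $F_j$ is injective near $L_j$, and $F_j^*dz=\eta\wedge dt$ by \eqref{eq:G}. By \eqref{eq:conv}, the $F_j$ converge locally uniformly to a holomorphic map $F:Y\times\C\to\C^2$ with $F^*dz=\eta\wedge dt$. In particular $F$ is locally biholomorphic.

Suppose that $F(a)=F(b)$ with $a\neq b$. Then for large $j$ the map $F_j$ takes the value $F(a)$ in two disjoint neighbourhoods of $a$ and $b$, which is impossible. So $F$ is injective.

Finally, \eqref{eq:Runge} gives $|P_{il}\circ F-f_i|\leq1/l$ on $L_l$. Hence the polynomials are dense in $\OO(F(Y\times\C))$. \qed

\subsection{Euclidean pairs}

We shall apply the Main Theorem through the following notion.

\begin{definition}
Let $\omega$ be a holomorphic $n$-form on an $n$-dimensional manifold $M$, $n\geq1$. We call $(M,\omega)$ a Euclidean pair if there is a biholomorphic map from $M$ onto a pseudoconvex Runge domain in $\C^n$ which pulls $dz$ back to a constant multiple of $\omega$.
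\end{definition}

If $(M,\omega)$ is Euclidean and $\omega\in\HH(M)$, then the corresponding domain has finite volume, and its Bergman space is $\{u/\omega:u\in\HH(M)\}$.

\begin{lemma}\label{le:ops}
Let $(M,\omega)$ be a Euclidean pair.

{\rm (1)} The pair $(Y_k\times M,\eta\wedge\omega)$ is Euclidean.

{\rm (2)} If $\psi$ is a continuous psh function on $M$ and $M'$ is a component of $\{\psi<c\}$, then $(M',\omega)$ is Euclidean.
\end{lemma}

\begin{proof}
(1) We may assume that $M\subset\C^n$ and $\omega=dz$. Then $Y_k\times M$ is Stein and Runge in $Y_k\times\C\times\C^{n-1}$. The map $F\times{\rm id}$ sends the latter manifold onto a Runge domain in $\C^{n+1}$, and it pulls the standard form back to $\eta\wedge\omega$.

(2) On a Stein manifold, the holomorphic hull of a compact set equals its psh hull. So the $\OO(M)$-hull of a compact subset of $\{\psi<c\}$ stays in $\{\psi<c\}$. Hence this open set, and each of its components, is Stein and Runge in $M$.
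\end{proof}

The pair $(T,\omega_T)$ is not Euclidean, because $\omega_T$ is not exact. It becomes Euclidean after we delete one transcendental curve. The reason is Serre's observation that $T$ is an affine line bundle over an elliptic curve (see \cite[Chapter VI, section 3]{Har70}).

\begin{proposition}\label{pr:Serre}
There is a closed analytic curve $\Gamma\subset T$ such that $(T\setminus\Gamma,\omega_T)$ is a Euclidean pair.
\end{proposition}

\begin{proof}
Write $Y_1=(\C/\Lambda)\setminus\{0\}$ with $\eta=du$ and $\Lambda=\Z e_1+\Z e_2$. Let $\zeta$ be the Weierstrass zeta function of $\Lambda$. Then $\zeta(u+e_j)=\zeta(u)+q_j$, and Legendre's relation says that $e_1q_2-e_2q_1=\pm2\pi i$. Identify $T$ with $\C^2/\Z^2$ by $w_j=e^{2\pi ia_j}$, and put
$$
u:=e_1a_1+e_2a_2,\qquad t:=q_1a_1+q_2a_2-\zeta(u),\qquad\Gamma:=\{u\in\Lambda\}/\Z^2 .
$$
The map $a\mapsto(u,t)$ is a biholomorphism from $\{u\notin\Lambda\}$ onto $(\C\setminus\Lambda)\times\C$. It transforms the translations by $\Z^2$ into the translations of $u$ by $\Lambda$, with $t$ fixed. So it induces a biholomorphism $T\setminus\Gamma\to Y_1\times\C$. The form $du\wedge dt=\pm2\pi i\,da_1\wedge da_2$ is a constant multiple of $\omega_T$, and the Main Theorem applies.
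\end{proof}

\section{Levi-flat models}

\subsection{Grauert's annulus bundles}

Let $E$ be an elliptic curve. Every line bundle of degree zero on $E$ has a Hermitian metric of zero curvature, which we denote by $|\cdot|$. We call $N_1,\dots,N_r\in{\rm Pic}^0(E)$ \emph{independent} if $N^\alpha:=\bigotimes N_j^{\alpha_j}$ is non-trivial for all $\alpha\in\Z^r\setminus\{0\}$. Almost every $r$-tuple is independent. The following example goes back to \cite{Gra63}.

\begin{lemma}\label{le:Grauert}
Let $N_1,\dots,N_r$ be independent and let $0<a<b$. Then every holomorphic function on
$$
A:=\{(v_1,\dots,v_r)\in N_1\oplus\dots\oplus N_r:a<|v_j|<b\ \text{for all } j\}
$$
is constant.
\end{lemma}

\begin{proof}
Expand the function in a Laurent series along the fibres. The coefficient of multidegree $\alpha$ is a holomorphic section of $N^{-\alpha}$ over $E$. It vanishes if $\alpha\neq0$ and is constant if $\alpha=0$.
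\end{proof}

This lemma and section 2 already suffice to disprove Conjecture \ref{conj}.

\begin{proposition}\label{pr:elem}
{\rm (1)} There is a pseudoconvex domain $\Omega\subset\C^2$ with $\dim A^2(\Omega)=1$.

{\rm (2)} There is a three dimensional Euclidean pair $(M,\omega)$ with $\HH(M)=\C\,\omega$.
\end{proposition}

\begin{proof}
Let $E$ be the compactification of $Y_1$, and take $A$ as in Lemma \ref{le:Grauert} with $a=1/e$ and $b=e$. In local fibre coordinates $w_j$, put
$$
\omega:=\eta\wedge\frac{dw_1}{w_1}\wedge\dots\wedge\frac{dw_r}{w_r}.
$$
This form does not depend on the trivializations. It is holomorphic without zeros near the compact set $\bar A$. By Lemma \ref{le:Grauert}, $\HH(A)=\C\,\omega$.

Let $A'$ be the part of $A$ over $Y_1$. By Lemma \ref{le:L2} (1), $\HH(A')=\C\,\omega$. The $N_j$ are holomorphically trivial over $Y_1$, so
$$
A'=\{\psi<1\}\subset Y_1\times(\C^*)^r,\qquad \psi:=\max_j\big|\log|v_j|\big| .
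$$
The function $\psi$ is psh, since each $\log|v_j|$ is pluriharmonic. Thus $A'$ is Stein.

For $r=1$ we have $A'\subset Y_1\times\C$, and $\Omega:=F(A')$ proves (1).

For $r=2$ put $M:=A'\setminus(Y_1\times\Gamma)$. It is connected, and $\HH(M)=\C\,\omega$ by Lemma \ref{le:L2} (1). It is a sublevel set of $\psi$ in $Y_1\times(T\setminus\Gamma)$, and $\omega=\eta\wedge\omega_T$. So $(M,\omega)$ is Euclidean by Proposition \ref{pr:Serre} and Lemma \ref{le:ops}.
\end{proof}

\noindent
\textbf{Remark.} \emph{For part (1) one could also use Theorem \ref{th:FW}. The domain in (1) has infinite volume, since $\eta\wedge dw/w$ is not exact on $A'$ and hence cannot correspond to a multiple of $dz$. To get finite volume in $\C^2$ we shall find a Levi-flat model inside $T$ itself.}

\subsection{Flat neighbourhoods of curves}

We use two linearization theorems. An element $N$ of a compact torus, such as ${\rm Pic}^0(E)$ or $S^1$, is called \emph{Diophantine} if there are $c,\mu>0$ with ${\rm dist}(N^j,1)\geq c\,j^{-\mu}$ for all $j\geq1$. Almost every element is Diophantine.

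\begin{theorem}[Arnol'd \cite{Arn76}, see also \cite{Ued83, Bru10}]\label{th:Arnold}
Let $C$ be a smooth elliptic curve in a complex surface. Assume that its normal bundle $N$ has degree zero and is Diophantine. Then a neighbourhood of $C$ is biholomorphic to a neighbourhood of the zero section in $N$, with $C$ corresponding to the zero section.
\end{theorem}

Now let $C$ be a cycle of smooth rational curves meeting transversally. A line bundle on $C$ of degree zero on each component is trivial on each component. It is determined by its \emph{monodromy} in $\C^*$, the product of the gluing constants at the nodes.

\begin{theorem}[Koike \cite{Koi17}, see also \cite{Koi18}]\label{th:Koike}
Let $C$ be a cycle of rational curves in a smooth complex surface. Assume that $\OO(C)|_C$ has degree zero on each component, and that its monodromy is a Diophantine element of $S^1$. Then $\OO(C)$ has a smooth Hermitian metric of zero curvature on a neighbourhood of $C$.
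\end{theorem}

\subsection{A model in the torus}

Let $a_j,b_j,c_j$, $1\leq j\leq3$, be the nine numbers $e^{2\pi i\sqrt p}$, where $p$ runs through the first nine primes. Since $1$ and the numbers $\sqrt p$ are linearly independent over $\mathbb Q$, these nine numbers are multiplicatively independent. Their product is Diophantine by Liouville's theorem, because $\sum\sqrt p$ is an irrational algebraic number.

Regard $T$ as the complement of the triangle $\{xyz=0\}$ in $\mathbb P^2$. Let $X$ be the blow-up of $\mathbb P^2$ at the nine points
$$
[0:1:-a_j],\qquad[-b_j:0:1],\qquad[1:-c_j:0],
$$
and let $C$ be the strict transform of the triangle. The form $\omega_T$ has simple poles along the triangle and no zeros, and the nine points are smooth points of the triangle. Hence $\omega_T$ extends to a holomorphic form without zeros on $X\setminus C$. The torus $T$ is the complement of the nine exceptional curves in $X\setminus C$.

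\begin{lemma}\label{le:nocurve}
The surface $X\setminus C$ contains no compact curve.
\end{lemma}

\begin{proof}
The exceptional curves meet $C$. So an irreducible compact curve in $X\setminus C$ would project to a plane curve $\{Q=0\}$, of degree $d\geq1$, which meets the triangle only in the nine points. Then $Q$ does not vanish at the vertices, and
\begin{align*}
Q(0,y,z)&=Q(0,0,1)\textstyle\prod_j(z+a_jy)^{l_j},\\
Q(x,0,z)&=Q(1,0,0)\textstyle\prod_j(x+b_jz)^{m_j},\\
Q(x,y,0)&=Q(0,1,0)\textstyle\prod_j(y+c_jx)^{n_j},
\end{align*}
with $\sum l_j=\sum m_j=\sum n_j=d$. Evaluate these identities at $(0,1,0)$, $(0,0,1)$ and $(1,0,0)$ respectively, and multiply. We get $\prod_ja_j^{l_j}b_j^{m_j}c_j^{n_j}=1$, which contradicts multiplicative independence.
\end{proof}

\begin{lemma}\label{le:exh}
There is a continuous psh exhaustion function $\Psi\geq0$ on $X\setminus C$ which is pluriharmonic on $\{\Psi>0\}$.
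\end{lemma}

\begin{proof}
Identify $C$ with the triangle. Then $\OO(C)|_C$ is $\OO(3)$ twisted by minus the sum of the nine points. On the three sides it is trivialized by the cubics
$$
\textstyle\prod_j(z+a_jy),\qquad\prod_j(x+b_jz),\qquad\prod_j(y+c_jx).
$$
Comparing these at the vertices, we find that the monodromy is $\prod_ja_jb_jc_j$ or its inverse, according to the orientation. So Theorem \ref{th:Koike} applies.

Let $s$ be the canonical section of $\OO(C)$, and let $W$ be a neighbourhood of $C$ such that the flat metric is defined near $\overline W$. Then $-\log|s|$ is pluriharmonic near $\overline W\setminus C$ and tends to $+\infty$ along $C$. Choose $c>\max_{\partial W}(-\log|s|)$. Put $\Psi:=\max\{-\log|s|-c,0\}$ on $W\setminus C$, and $\Psi:=0$ outside $W$.
\end{proof}

\begin{proposition}\label{pr:dim2}
There is a two dimensional Euclidean pair $(M,\omega)$ with $\HH(M)=\C\,\omega$.
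\end{proposition}

\begin{proof}
Let $D$ be a component of $\{\Psi<1\}$. It is relatively compact in $X\setminus C$, and $\Psi=1$ on its non-empty boundary. We claim that every $f\in\OO(D)$ is constant.

Assume not, and put $D^+:=D\cap\{\Psi>0\}$. The set $\Psi(D)$ contains an interval $(1-\varepsilon,1)$, so it contains a regular value $r\in(0,1)$ of $\Psi|_{D^+}$. Then $\Sigma:=D\cap\{\Psi=r\}$ is a non-empty compact real hypersurface. Near each of its points, $\Psi$ is the real part of a holomorphic submersion. So through each point of $\Sigma$ there is a holomorphic disc contained in $\Sigma$.

Let $q$ be a maximum point of $|f|$ on $\Sigma$. By the maximum principle, $f$ is constant on the disc through $q$. Since $f$ is non-constant on the connected manifold $D$, the set $\{f=f(q)\}\cap D^+$ is an analytic curve. Let $Z$ be its irreducible component containing the disc. The pluriharmonic function $\Psi$ equals $r$ on the disc, hence on all of $Z$. So $Z$ is a closed subset of $\Sigma$, and therefore a compact curve in $X\setminus C$. This contradicts Lemma \ref{le:nocurve}, and the claim follows.

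The form $\om{}$\!$\omega_T$ is holomorphic without zeros near $\overline D$. By the claim, $\HH(D)=\C\,\omega_T$. Put
$$
M:=D\cap(T\setminus\Gamma).
$$
It is obtained from $D$ in two steps: we delete the exceptional curves, and then the curve $\Gamma$, which is closed in $T$. Hence $M$ is connected, and two applications of Lemma \ref{le:L2} (1) give $\HH(M)=\C\,\omega_T$. Moreover, $M$ is a component of the set $\{\Psi<1\}$ in $T\setminus\Gamma$. By Proposition \ref{pr:Serre} and Lemma \ref{le:ops} (2), the pair $(M,\omega_T)$ is Euclidean.
\end{proof}

\section{Applications to Bergman spaces}

\subsection{Proof of Theorems A and B}

Let $(M,\omega)$ be a Euclidean pair of dimension $n$ with $\HH(M)=\C\,\omega$. The corresponding domain in $\C^n$ is pseudoconvex and Runge. It has finite volume, and its Bergman space consists of the constants.

By Lemma \ref{le:ops} (1), the pair $(Y_k\times M,\eta\wedge\omega)$ is Euclidean of dimension $n+1$. By Lemma \ref{le:L2} (2) and \eqref{eq:HY},
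\begin{equation}\label{eq:step}
\HH(Y_k\times M)={\rm span}\,\{1,x,\dots,x^{k-1}\}\cdot\eta\wedge\omega .
\end{equation}
Start from the pair in Proposition \ref{pr:dim2} and apply \eqref{eq:step} repeatedly with $k=1$. This proves Theorem A for all $n\geq2$.

Now apply \eqref{eq:step} once more, with arbitrary $k$, to the pair of dimension $n-1\geq2$. We obtain a pseudoconvex Runge domain in $\C^n$ whose Bergman space has dimension $k$ and contains the constants. This proves Theorem B. \qed

\medskip

\noindent
\textbf{Remark.} \emph{One may start from Proposition \ref{pr:elem} (2) instead. Thus Theorem A for $n\geq3$ and Theorem B for $n\geq4$ do not depend on Theorem \ref{th:Koike}.}

\subsection{Proof of Theorem B'}

Choose a non-empty affine Zariski open set $X'\subset X$ with trivial tangent bundle. Since $n\geq2d+1$, the Stein manifold $X'$ has a proper holomorphic embedding in $\C^n$. The normal bundle is stably trivial of rank $n-d>d$, and $X'$ has the homotopy type of a CW complex of real dimension at most $d$. So this bundle is topologically trivial, and by Grauert's Oka principle it is holomorphically trivial. Theorem \ref{th:FW} now gives an open holomorphic embedding of $X'\times\C^{n-d}$ in $\C^n$.

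Let $\Omega'\subset\C^{n-d}$ be given by Theorem A, and let $\Omega$ be the image of $X'\times\Omega'$. It is Stein, hence pseudoconvex. By Lemma \ref{le:L2},
$$
\HH(X'\times\Omega')=H^0(X,K_X)\wedge dz_1\wedge\dots\wedge dz_{n-d}.
$$
Take for $\pi$ the projection to $X'$, and for $\sigma$ a suitable constant multiple of $dz_1\wedge\dots\wedge dz_{n-d}$. The isometry follows from Fubini's theorem. \qed

\subsection{Proof of Theorem C}

Let $C_0\subset\mathbb P^2$ be a smooth cubic. The map
$$
C_0\to{\rm Pic}^0(C_0),\qquad p\mapsto\OO(3)|_{C_0}\otimes\OO(-9p),
$$
is surjective. So we can fix $p$ whose image $N$ is Diophantine. Choose an affine chart $\C^2\subset\mathbb P^2$ with $p$ on the line at infinity, and let $P$ be the cubic polynomial defining $C_0$ in this chart.

Blow up $p$. Then blow up the point above $p$ on the strict transform of $C_0$, and continue until nine blow-ups have been made. Call the resulting surface $X$, and let $C$ be the final strict transform of $C_0$. The normal bundle of $C$ is $N$. All centres lie over the line at infinity, so $\C^2$ is the complement of a curve in $X$. As in section 3.3, the form
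$$
\omega:=\frac{dz_1\wedge dz_2}{P}
$$
is holomorphic without zeros on $X\setminus C$.

By Theorem \ref{th:Arnold}, we may identify a neighbourhood of $C$ with $\{v\in N:|v|<b\}$ for some $b>0$. Fix $0<a<b$ and put
$$
D:=X\setminus\{|v|\leq a\},\qquad\Omega:=D\cap\C^2 .
$$
Every component of $D$ meets the connected collar $\{a<|v|<b\}$. Hence $D$ is connected, and so is $\Omega$. The boundary of $\Omega$ in $\C^2$ is $\{|v|=a\}\cap\C^2$. This is a smooth real analytic hypersurface, defined by the pluriharmonic function $\log(a/|v|)$. So $\Omega$ is locally pseudoconvex, and therefore pseudoconvex.

Since $N$ is not torsion, Lemma \ref{le:Grauert} shows that every holomorphic function on $D$ is constant on the collar, and hence on $D$. As $D$ is relatively compact in $X\setminus C$, we get $\HH(D)=\C\,\omega$. By Lemma \ref{le:L2} (1), $\HH(\Omega)=\C\,\omega$. That is, $A^2(\Omega)$ is spanned by $1/P$. \qed

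\end{document}
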